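\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{df}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\mc}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Pmp}{\mathcal{P}^{MP}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Rs}{R^{\rm sys}}

\title{Ruelle's Probability Cascades and Diluted Spin Glasses without Convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider diluted Ising spin glasses whose interaction is invariant in law under flipping any of its arguments. We prove that the pressure has a thermodynamic limit, given by a variational principle over Ruelle's Probability Cascades (RPC). No convexity, positivity or parity is assumed. The limit is the smallest value of the M\'ezard-Parisi functional on approximate solutions of the cavity equation. It follows that the normalized optimum of a random Boolean constraint satisfaction problem with random negations converges, whatever the predicate. The proof rests on a concavity property of the one-site functional and on a factorization property of spins attached to a cascade. As an example, we obtain the M\'ezard-Parisi formula for $K$-SAT in its usual form for every $K$.
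\end{abstract}

\section{Introduction}

A diluted spin glass on $N$ spins $\sigma\in\{\pm1\}^N$ is defined by the Hamiltonian
$$H_N(\sigma)=\sum_{a=1}^{M}\theta_a(\sigma_{i(a,1)},\dots,\sigma_{i(a,K)}).$$
Here $K\geq2$, the number $M$ of clauses is Poisson with mean $\alpha N$, and the indices are independent and uniform on $[N]=\{1,\dots,N\}$. The $\theta_a$ are independent copies of a random function $\theta:\{\pm1\}^K\to[-b,b]$. Our only assumption is {\it gauge invariance}: for every $\epsilon\in\{\pm1\}^K$, the function $\theta(\epsilon_1\sigma_1,\dots,\epsilon_K\sigma_K)$ has the law of $\theta$. The main example is $\theta=\beta f(\epsilon_1\sigma_1,\dots,\epsilon_K\sigma_K)$, where $f$ is an arbitrary Boolean predicate and the $\epsilon_j$ are uniform signs. This includes $K$-SAT, the Viana-Bray model and the diluted $K$-spin model ($K$-XORSAT). With $Z_N=\sum_\sigma e^{H_N(\sigma)}$, we write
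$$p_N(0)=\frac1N\E\log Z_N,\qquad p_N(m)=\frac1{mN}\log\E Z_N^m\quad(0<m<1).$$

M\'ezard and Parisi \cite{MP} predicted that the pressure $p_N(0)$ converges to the value of a functional $\Pmp(\rho)$ at a solution of a cavity equation $\rho=\Gamma\rho$. The order parameter $\rho$ is the law of a single spin on an RPC \cite{Ruelle}. The rigorous theory is based on interpolation, and interpolation needs the clause to be convex, in a suitable sense, as a function of the empirical law of $n$ replicas, for every $n$. Under hypotheses of this kind, $\Pmp$ is an upper bound \cite{FL,PT} and the limit exists \cite{BGT,AM,Gam}. The limit is then given by a variational principle of Aizenman-Sims-Starr ($AS^2$) type \cite{ASS} over general spin distributions \cite{Pspin,COP}. Following work of Panchenko \cite{Pfinite}, the M\'ezard-Parisi formula itself was recently proved for the even-arity models of \cite{PT} in \cite{OAI}.

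The convexity hypothesis is restrictive. It already fails for the $K$-spin model with $K$ odd, where two replicas produce an odd power of the overlap. For a general predicate, even the existence of $\lim p_N(0)$ was open to our knowledge. The optimum was known to leading orders as $\alpha\to\infty$ \cite{JMSS}. For fully connected Gaussian models, on the other hand, convexity has been removed during the past year \cite{CIM,BM,CHI}. The order parameter there is only a path of overlaps, whereas a diluted model involves the multi-overlaps of all orders.

The goal of this paper is to compute the pressure of every gauge invariant model, at every density and temperature. We prove (Theorem \ref{main}) that
\begin{equation}
\lim_{N\to\infty}p_N(0)=\inf_q\Big\{V(q)-\langle q,\rho_q\rangle+\alpha\,\En(\rho_q)\Big\}.
\label{intro formula}
\end{equation}
The infimum is over symmetric Poisson fields $q$ acting on one spin on an RPC. The term $V(q)$ is the pressure of that spin and $\rho_q$ is its law. The terms $\langle q,\rho_q\rangle$ and $\En(\rho_q)$ are the responses of independent such spins to the field and to a clause. Equivalently, the limit is the smallest value of $\Pmp$ on approximate solutions of the cavity equation. In particular, every exact solution gives an upper bound. The same statements hold for $p_N(m)$.

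The plan of the proof is the one used by Chen, Issa and Mourrat \cite{CIM} for Gaussian models. One bound comes from Mourrat's contact point argument \cite{Mourrat}, the other from the $AS^2$ scheme, and they meet because the one-site functional is concave (see also \cite{Ho}). Two ingredients are needed in the diluted case. The first is the concavity of $V$, which we derive from infinite divisibility and a reverse Cauchy-Schwarz inequality. The second is that the spins of {\it any} system, attached to a fine cascade and slightly perturbed, respond to clauses as independent copies of one $\rho$. This must hold at parameters selected by a maximization, and not only on average. The device of using many close exponents, so that postponing information by one level costs little, is borrowed from \cite{OAI}. Lemma \ref{additivity} is a relative of the pinning lemma \cite{Montanari,CKPZ}. Throughout, we compute with RPC's as in \cite{Arguin}: quasi-stationarity turns functionals into recursions, and derivatives are expectations under a backward distribution. No result on ultrametricity is used.

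The paper is organized as follows. Section \ref{cascades} sets up the cascades. Section \ref{functional} defines the functionals and proves concavity. Section \ref{factorization} proves the factorization property. Section \ref{principle} proves the formula and applies it to constraint satisfaction. Two appendices collect routine facts.

Gauge invariance is essential to our proof of concavity. For models without it, such as minimum bisection, we do not settle the existence of the limit (see \cite{Gam} for the general question). We also do not show that the infimum is attained.

\section{Ruelle's Probability Cascades}
\label{cascades}

\subsection{The Recursion}
Fix $k\geq0$ and exponents $\x=(x_0,\dots,x_{k+1})$ with
$$0\leq x_0<x_1<\dots<x_{k+1}=1,\qquad |\x|:=\max_{1\leq l\leq k+1}(x_l-x_{l-1}).$$
Let $\F_0\subset\dots\subset\F_{k+1}$ be a filtration of a standard probability space, and let $\F_{-1}$ be trivial. Randomness first seen in $\F_l$ is said to be {\it at level $l$}. Set $L_a[Y|\G]=a^{-1}\log\E[e^{aY}|\G]$ and $L_0[Y|\G]=\E[Y|\G]$. For a variable $U$ with all exponential moments, define
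$$T_{k+1}U=U,\qquad T_{l-1}U=L_{x_l}[T_lU|\F_{l-1}],\qquad TU=T_{-1}U,\qquad RU=\frac{e^{x_0TU}-1}{x_0},$$
with $R=T$ if $x_0=0$. Note that $RU$ is linear in the law of the randomness at level $0$.

Attach independent copies of the randomness at level $l$ to the vertices at depth $l$ of an RPC with parameters $x_1,\dots,x_k$ and weights $(\xi_n)_{n\in\N^k}$. Quasi-stationarity then gives
$$T_0U=\E\left[\log\frac{\sum_n\xi_ne^{T_kU(n)}}{\sum_n\xi_n}\,\Big|\,\F_0\right],$$
see \cite{Arguin} and \cite[Chapter 2]{Pbook}. We only use the recursion. It is monotone in $U$, and it is additive over independent variables with independent filtrations. It is unchanged if we insert a level without randomness, or split a level into two steps with the same exponent. The next proposition holds for any nondecreasing exponents in $[0,1]$.

\begin{prop}[Backward Distribution]
\label{backward}
Let $\prob^U$ have density $\prod_{l=0}^{k+1}e^{x_l(T_lU-T_{l-1}U)}$, and let $T^U$ be the recursion under $\prob^U$. Then
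\begin{equation}
T_l(U+U')=T_lU+T^U_lU'.
\label{chain}
\end{equation}
If $|U|,|U'|\leq B$, then
\begin{equation}
|T_lU-T_lU'|\leq e^{2B}\,\E\big[|U-U'|\,\big|\F_l\big].
\label{lip}
\end{equation}
\end{prop}
\begin{proof}
The $l$-th factor of the density has mean one given $\F_{l-1}$, and \eqref{chain} follows by descending induction. Hence the derivative of $T_l$ at $U$ is the conditional expectation under $\prob^U$ given $\F_l$. Summation by parts shows that the conditional density is at most $e^{2B}$ if $|U|\leq B$. Integrating along the segment from $U$ to $U'$ gives \eqref{lip}.
\end{proof}

\begin{lem}[Change of Exponent]
\label{exponent}
\begin{enumerate}[(i)]
\item If $|Y|\leq B$ and $0\leq a\leq a'\leq1$, then
$$0\leq L_{a'}[Y|\G]-L_a[Y|\G]\leq(a'-a)e^{2B}\Var(Y|\G).$$
\item If $(Y_l)$ is adapted, $|Y_l|\leq B$ and $Y_{l-1}\geq\E[Y_l|\F_{l-1}]-r_l$ with $r_l\geq0$, then
$$\sum_l\E\Var(Y_l|\F_{l-1})\leq4B^2+4B\sum_l\E r_l.$$
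\end{enumerate}
\end{lem}
\begin{proof}
For $\phi(a)=\log\E[e^{aY}|\G]$ we have $(\phi/a)'=a^{-2}\int_0^as\phi''(s)ds$ and $0\leq\phi''\leq e^{2B}\Var(Y|\G)$. This is (i). For (ii), put $Z_l=B-Y_l\in[0,2B]$. Then $\E[Z_l|\F_{l-1}]^2\geq Z_{l-1}^2-4Br_l$, so the $l$-th term is at most $\E Z_l^2-\E Z_{l-1}^2+4B\,\E r_l$.
\end{proof}

\subsection{Cascades of Spins and of Tests}
For a compact metric space $S$, let $\mc_{k+1}(S)=S$ and let $\mc_{l-1}(S)$ be the space of probability measures on $\mc_l(S)$. These spaces are compact for the iterated Kantorovich distance (Appendix \ref{app:topo}).

\begin{df}[Cascade]
The {\rm states} of an $S$-valued variable $s$ are $\tau_{k+1}=s$ and $\tau_{l-1}=\text{\rm Law}(\tau_l|\F_{l-1})\in\mc_{l-1}(S)$. Its {\rm cascade} is $\tau_{-1}$. A {\rm spin cascade} is an element of $\mc_{-1}(\{\pm1\})$. A {\rm test} of arity $D$ and amplitude $B$ is a cascade of functions $u:\{\pm1\}^D\to[-B,B]$. A {\rm field} is a test of arity one.
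\end{df}

Every cascade is realized by the Markov chain in which $\tau_l$ is sampled from $\tau_{l-1}$. We use the same letter for a test and for the endpoint of its chain. By descending induction, the recursion applied to a function of independent variables depends on them only through their states.

Fix $D$ and $B$, and write $\mc_l$ for the space of states of tests at level $l$. In this section and in Section \ref{factorization}, $C$ denotes constants that depend only on $D$ and $B$. Suppose the probability space carries spins $\sigma\in\{\pm1\}^N$. For $w\in\mc_l$ and $I\in[N]^D$, define the {\it response}
$$h_l(w,I)=T_l\,u(\sigma_I),$$
where $u$ is the endpoint of an independent chain started from $w$ at level $l$. The response is $\F_l$-measurable, bounded by $B$ and $e^{2B}$-Lipschitz in $w$ (Appendix \ref{app:topo}). It satisfies
\begin{equation}
e^{x_lh_{l-1}(w,I)}=\int w(dw')\,\E\big[e^{x_lh_l(w',I)}\big|\F_{l-1}\big].
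\label{hrec}
\end{equation}

\subsection{A Uniform Bound on the Jumps}
The response to a fixed test has large increments at a few levels only. We need this for all tests at once, although the spaces $\mc_l$ grow with $k$.

\begin{prop}[Jumps of the Responses]
\label{jumps}
There is a function $\omega_1$, depending only on $D$ and $B$, with $\omega_1(0+)=0$ and the following property. For any spins, any $I$ and any $\sigma$-algebras $\F_{l-1}\subset\F'_l\subset\F_l$,
$$\sum_{l=0}^k(x_{l+1}-x_l)\,\E\sup_{w\in\mc_l}\Var\big(h_l(w,I)\big|\F'_l\big)\leq\omega_1(|\x|).$$
\end{prop}
\begin{proof}
Let $\eta\geq|\x|$. Choose levels $0=l_0<\dots<l_J=k+1$ with $x_{l_{j+1}}-x_{l_j}\leq2\eta$ and $J\leq1+1/\eta$. Take $l_j\leq l<l_{j+1}$ and $w\in\mc_l$. Let $v$ be the test obtained by postponing each later step of the chain of $w$ to the first of the levels $l_{j+1},\dots,l_J$ that is not earlier than that step.

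Consider the two recursions that only use the filtration at the levels $l,l_{j+1},\dots,l_J$. The step into $l_{i+1}$ has exponent $x_{l_i}$ in the first, $T^-$, and $x_{l_{i+1}}$ in the second, $T^+$. They are the same for $w$ and $v$. Since $L_a$ increases with $a$, both $h_l(w,I)$ and $h_l(v,I)$ lie between $T^-$ and $T^+$. Let $Y_i$ be the value of $T^-$ at level $l_i$, which is a supermartingale in $i$. Change the exponents one step at a time. By \eqref{lip} and Lemma \ref{exponent}, applied conditionally on $\F_l$,
$$T^+-T^-\leq2\eta e^{4B}\sum_{i\geq j}\E\big[\Var(Y_{i+1}|\F_{l\vee l_i})\big|\F_l\big]\leq C\eta.$$

The test $v$ is described by a point of the $(J-j)$-fold iterated space of probability measures on $[-B,B]^{\{\pm1\}^D}$. This space has an $\eta$-net $\mathcal N_j$ whose size is at most some $n(\eta)$ independent of $k$. Therefore
$$\sup_w\Var(h_l(w,I)|\F'_l)\leq C\eta^2+2\sum_{v\in\mathcal N_j}\Var(h_l(v,I)|\F'_l).$$
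For fixed $v\in\mathcal N_j$, the process $h_l(v,I)$ is a supermartingale for $l_j-1\leq l<l_{j+1}$. Also $\E\Var(\cdot|\F'_l)\leq\E\Var(\cdot|\F_{l-1})$. By Lemma \ref{exponent}(ii), the sum in the statement is at most $C\eta^2+8B^2J\,n(\eta)|\x|$. Take the infimum over $\eta\geq|\x|$.
\end{proof}

\section{The M\'ezard-Parisi Functional}
\label{functional}

\subsection{The Functionals}
Permuting the arguments of $\theta$ at random does not change the law of $H_N$. We may thus assume that the law of $\theta$ is also invariant under permutations. We regard $\theta$ as a test whose randomness is all at level $0$.

A field is {\it symmetric} if its cascade is invariant under $u\mapsto u(-\,\cdot)$. A {\it trial field} is a finite measure $q=cu$ on states at level $0$, where $c\geq0$ and $u$ is a symmetric field of any finite amplitude. Trial fields form a convex cone. Let
$$U_q(\sigma)=\sum_{a=1}^du_a(\sigma),$$
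where the $u_a$ are independent copies of $u$, the number $d$ is Poisson with mean $c$ at level $0$, and $\sigma$ is a uniform sign at level $k+1$.

\begin{df}
Set $V(q)=\log2+TU_q(\sigma)$, and let $\rho_q$ be the cascade of $\sigma$ under $\prob^{U_q(\sigma)}$. For independent spins $\sigma^j$ with cascades $\rho_j$, set
$$\langle q,\rho_1\rangle=c\,Ru(\sigma^1),\qquad\En(\rho_1,\dots,\rho_K)=R\,\theta(\sigma^1,\dots,\sigma^K),$$
and $\En(\rho)=\En(\rho,\dots,\rho)$. The variational functional is
$$\Pp(q)=V(q)-\langle q,\rho_q\rangle+\alpha\En(\rho_q).$$
\end{df}

For a spin cascade $\rho$, the field $\theta(\cdot,\sigma^2,\dots,\sigma^K)$ built from independent spins with cascade $\rho$ is symmetric, by gauge invariance. Let $q_\rho$ be $K\alpha$ times this field.

\begin{df}
The cavity map and the M\'ezard-Parisi functional are
$$\Gamma\rho=\rho_{q_\rho},\qquad\Pmp(\rho)=V(q_\rho)-(K-1)\alpha\En(\rho).$$
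We set $\Delta(\rho,\rho')=\sup_u|\langle u,\rho\rangle-\langle u,\rho'\rangle|$, where $u$ ranges over symmetric fields of amplitude $b$.
\end{df}

For $x_0=0$, $\Pmp$ is the usual functional of \cite{MP,PT}. In each of its arguments, $\En$ has the form $\langle u,\cdot\rangle$ with $u$ symmetric of amplitude $b$. Changing one argument at a time, we see that
\begin{equation}
\langle u,\rho\rangle\leq\langle u,\rho'\rangle+\eta\ \text{ for all such $u$}\quad\Longrightarrow\quad\En(\rho)\leq\En(\rho')+K\eta.
\label{monotone}
\end{equation}
Moreover, with $\rho'=\Gamma\rho$,
\begin{equation}
\Pp(q_\rho)-\Pmp(\rho)=\alpha\big[\En(\rho')-K\En(\rho',\rho,\dots,\rho)+(K-1)\En(\rho)\big].
\label{difference}
\end{equation}
The absolute value of this difference is therefore at most $2K\alpha\Delta(\rho,\Gamma\rho)$.

\subsection{Concavity}
We start with the usual replica expansion, written level by level.

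\begin{lem}[Tree Expansion]
\label{tree}
Let $x_0>0$. There are a countable set of indices $\gamma$, integers $|\gamma|\geq1$, weights $b_\gamma\geq0$ with sum one, and functions $\phi_\gamma:\mc_0([-1,1])\to[-1,1]$ with the following property. Let $z_1,\dots,z_n\in[-1,1]$ be independent, with states $\tau^j_0$ at level $0$. Let $\kappa\in[-1,1]$ be such that $1-\kappa z_1\cdots z_n$ is bounded away from $0$. Then
$$\exp\big(x_0T_0\log(1-\kappa z_1\cdots z_n)\big)=1-\sum_\gamma b_\gamma\kappa^{|\gamma|}\prod_{j=1}^n\phi_\gamma(\tau^j_0).$$
The $\phi_\gamma$ are nonnegative on states of nonnegative variables.
\end{lem}
\begin{proof}
We show that $A_l=\exp(x_lT_l\log(1-\kappa z_1\cdots z_n))$ has such an expansion in the states at level $l$. For $l=k+1$ there is one term. By independence, the conditional expectation given $\F_{l-1}$ replaces each $\phi_\gamma(\tau^j_l)$ by $\int\phi_\gamma d\tau^j_{l-1}$. Next, $A_{l-1}=\E[A_l|\F_{l-1}]^a$ with $a=x_{l-1}/x_l\in(0,1)$. For $|y|\leq1$ we have $(1-y)^a=1-\sum_{r\geq1}c_ry^r$, with $c_r>0$ and $\sum c_r=1$. Expanding the powers gives a series of the same form, indexed by finite sequences of the previous indices.
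\end{proof}

\begin{thm}[Concavity of $V$]
\label{concavity}
Let $x_0>0$. The functional $V$ is concave on trial fields, and for any $q,q_0$,
\begin{equation}
V(q)-\langle q,\rho_{q_0}\rangle\leq V(q_0)-\langle q_0,\rho_{q_0}\rangle.
\label{tangent}
\end{equation}
\end{thm}
\begin{proof}
Let $U$ and $U'$ be independent copies of $U_{q/2}$ and $U_{q'/2}$, and let $\epsilon$ be a uniform sign at level $0$. By symmetry and by superposition of Poisson processes, $U(\sigma)+U'(\epsilon\sigma)$ realizes $U_{(q+q')/2}(\sigma)$.

For fixed $s=\pm1$, write $\E[e^{U(s)}|\F_k]=W(1+\mu s)$. Here $W>0$, and $|\mu|<1$ uniformly once $\F_0$ is given. Define $W'$ and $\mu'$ from $U'$ in the same way. Averaging over $\sigma$ gives
$$T_k\big(U(\sigma)+U'(\epsilon\sigma)\big)=\log W+\log W'+\log(1+\epsilon\mu\mu').$$
The backward distribution of $\log W+\log W'$ is the product of the backward distributions of the two terms, so $\mu$ and $\mu'$ are still independent under it. Let $\tau$ and $\tau'$ be their states at level $0$ for these distributions. Put $A=e^{x_0T_0\log W}$ and $A'=e^{x_0T_0\log W'}$. By \eqref{chain} and Lemma \ref{tree},
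$$\exp\big(x_0T_0(U(\sigma)+U'(\epsilon\sigma))\big)=AA'\Big(1-\sum_\gamma b_\gamma(-\epsilon)^{|\gamma|}\phi_\gamma(\tau)\phi_\gamma(\tau')\Big).$$
The average over $\epsilon$ removes the terms with $|\gamma|$ odd. Set $a(q)=\E A$ and let $\psi(q)\in\ell^2$ be the vector with entries $\sqrt{b_\gamma}\,\E[A\phi_\gamma(\tau)]$ for $|\gamma|$ even. We have shown that
$$Q\Big(\frac{q+q'}2\Big)=a(q)a(q')-\psi(q)\cdot\psi(q'),\qquad Q:=e^{x_0(V-\log2)}.$$
Taking $q'=q$ gives $Q(q)=a(q)^2-|\psi(q)|^2>0$. Hence
$$Q\Big(\frac{q+q'}2\Big)\geq a(q)a(q')-|\psi(q)||\psi(q')|\geq\sqrt{Q(q)Q(q')}.$$
Thus $V$ is midpoint concave. It is smooth along segments, so it is concave. By \eqref{chain} and \eqref{first derivative}, its derivative at $q_0$ in the direction $q-q_0$ is $\langle q,\rho_{q_0}\rangle-\langle q_0,\rho_{q_0}\rangle$. This gives \eqref{tangent}.
\end{proof}

\section{The Factorization Property}
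\label{factorization}

In this section $x_0>0$, and no symmetry is needed. A {\it system} is a random function $H$ on $\{\pm1\}^N$ with all exponential moments, together with an independent uniform $\sigma$ at level $k+1$. Its {\it value} is $F=N\log2+TH(\sigma)$.

Fix $D$, $B$, finite sets $\V_l\subset\mc_l$ for $0\leq l\leq k$, a number $\Lambda>0$ and $\lambda\in[\Lambda,2\Lambda]^{\V_0}$. We perturb the system as follows. At level $l$, for each $w\in\V_l$, sample a uniform Poisson process on $[0,1]\times[N]^D$. Its total intensity is $\lambda_w$ if $l=0$ and $\Lambda$ otherwise. Each point $(t,I)$ adds to $H$ a term $u(\sigma_I)$, where $u$ is an independent chain started from $w$ at level $l$. By \eqref{size}, the perturbation changes $F$ by an amount bounded independently of $N$ and $\lambda$.

\begin{df}
The perturbation is {\rm $\delta$-admissible} if each $\V_l$ is a $\delta$-net of $\mc_l$, if $\Lambda\geq\delta^{-2}\sum_l|\V_l|$, and if $\partial^2_{\lambda_w}F\leq\delta$ at $\lambda$ for each $w\in\V_0$.
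\end{df}

For the rest of the section, $\prob$ is the backward distribution of the perturbed Hamiltonian, and the responses $h_l$ are computed under $\prob$. The tuples $I,I'$ are independent and uniform on $[N]^D$, and $\E$ includes the average over them. Conditional expectations are taken with $I,I'$ fixed. For an independent test $u$, let $\Rs(u)=R\,u(\sigma_I)$ under $\prob$, with $I$ at level $0$. By \eqref{chain}, adding $u(\sigma_I)$ to the Hamiltonian multiplies $e^{x_0F}$ by $1+x_0\Rs(u)$.

\begin{thm}[Factorization]
\label{factor}
There is a function $\omega=\omega_{D,B}$ with $\omega(0+)=0$, and for each $\x$ a number $\delta_0=\delta_0(\x,D,B)>0$, such that the following holds. For any system with a $\delta_0$-admissible perturbation, there is a spin cascade $\rho$ such that
$$\big|\Rs(u)-R\,u(\sigma^1,\dots,\sigma^D)\big|\leq\omega(|\x|)$$
for all tests $u$ of arity $D$ and amplitude $B$. Here $\sigma^1,\dots,\sigma^D$ are independent spins with cascade $\rho$.
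\end{thm}

Tests of smaller arity are included, since a test may ignore some arguments. In the proof the perturbation is $\delta$-admissible. We write $o(1)$ for a quantity bounded by a function of $(\delta,\x,D,B)$ that tends to zero with $\delta$.

\subsection{Additivity inside a Level}
For $t\in[0,1]$, let $\F_{l,t}$ contain all of $\F_l$ except the Poisson points of level $l$ with time larger than $t$. Set
$$g_{l,t}(w,I)=\E\big[e^{x_lh_l(w,I)}\big|\F_{l,t}\big].$$
Define $g^{(2)}_{l,t}(w,I,I')$ in the same way from $u(\sigma_I)+u'(\sigma_{I'})$, where $u,u'$ are independent chains started from $w$.

\begin{lem}[Additivity]
\label{additivity}
For $0\leq l\leq k$ there is $t_l\in[0,1]$ such that, for all $w\in\mc_l$,
$$\E\big|g^{(2)}_{l,t_l}(w,I,I')-g_{l,t_l}(w,I)\,g_{l,t_l}(w,I')\big|^2\leq C\delta^2.$$
\end{lem}
\begin{proof}
Let $Z_t(U)$ be the conditional expectation of $e^{x_lT_l(H+U)}$ given $\F_{l,t}$, where the recursion and the expectation are taken under the original law and $H$ includes the perturbation. Then $g_{l,t}(w,I)=Z_t(u(\sigma_I))/Z_t(0)$. Up to a factor that is $\F_{l-1}$-measurable, $Z_t(0)$ is the density of $\prob$ on $\F_{l,t}$.

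At a Poisson point of type $(w,I)$, the process $Z_t(U)$ jumps to $Z_{t-}(U+u(\sigma_I))$. By Girsanov's theorem for point processes \cite[Chapter VI]{Bremaud}, such points have under $\prob$ an intensity at least $\Lambda N^{-D}g_{l,t-}(w,I)\geq\Lambda N^{-D}e^{-B}$. At such a point, the $\prob$-martingale $g_{l,t}(w,I')$ jumps to $g^{(2)}_{l,t-}(w,I,I')/g_{l,t-}(w,I)$. This martingale is bounded by $e^B$, so the expected sum of its squared jumps is at most $e^{2B}$. For $w\in\V_l$ we get
$$\int_0^1\E\big|g^{(2)}_{l,t}(w,I,I')-g_{l,t}(w,I)g_{l,t}(w,I')\big|^2dt\leq\frac{e^{5B}}\Lambda.$$
Sum over $\V_l$ and choose $t_l$ at which the integrand is at most its mean. The bound extends to all $w$ because $g$ and $g^{(2)}$ are Lipschitz in $w$.
\end{proof}

Put $\F'_l=\F_{l,t_l}$ and $g_l=g_{l,t_l}$ for $l\leq k$, so that $\F_{l-1}\subset\F'_l\subset\F_l$. At the last level put $\F'_{k+1}=\F_{k+1}$ and $g_{k+1}(w,I)=e^{w(\sigma_I)}$. Additivity is exact there.

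\begin{lem}[Decorrelation]
\label{decorrelation}
Let $1\leq l\leq k+1$ and $w\in\mc_l$. If $|Z|\leq1$ and $Z$ does not depend on $I$, then
$$\E\big|\Cov(g_l(w,I),Z\,|\F'_{l-1})\big|=o(1).$$
For $w\in\mc_0$, the variance of $N^{-D}\sum_Ig_0(w,I)$ is $o(1)$.
\end{lem}
\begin{proof}
Write $g_I=g_l(w,I)$, $\bar g_I=\E[g_I|\F_{l-1}]$ and $a=x_{l-1}/x_l\in[x_0,1)$. Consider the positive semi-definite matrices
$$\Sigma^1_{II'}=\Cov(\bar g_I,\bar g_{I'}|\F'_{l-1}),\qquad\Sigma^2_{II'}=\E\big[\Cov(g_I,g_{I'}|\F_{l-1})\big|\F'_{l-1}\big].$$
Their sum $\Sigma$ is the covariance of $(g_I)$ given $\F'_{l-1}$.

Let $w^\eta\in\mc_{l-1}$ be the state that moves to $w$ with probability $\eta$ and to the zero test otherwise. By \eqref{hrec},
$$g_{l-1}(w^\eta,I)=\E[A_I^a|\F'_{l-1}],\qquad A_I=1+\eta(\bar g_I-1).$$
For two independent copies of $w^\eta$, the same computation gives
$$g^{(2)}_{l-1}(w^\eta,I,I')=\E\Big[\Big(A_IA_{I'}+\eta^2\big(\E[g^{(2)}_l(w,I,I')|\F_{l-1}]-\bar g_I\bar g_{I'}\big)\Big)^a\Big|\F'_{l-1}\Big].$$
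Expand in $\eta$ and use Lemma \ref{additivity} at level $l$. Up to an error at most $C(\eta^3+\delta)$ in $L^2$,
$$g^{(2)}_{l-1}(w^\eta,I,I')-g_{l-1}(w^\eta,I)g_{l-1}(w^\eta,I')=\eta^2\big(a^2\Sigma^1+a\Sigma^2\big)_{II'}.$$
The left side is at most $C\delta$ in $L^2$, by Lemma \ref{additivity} at level $l-1$. Let $\|\Sigma\|^2=N^{-2D}\sum_{I,I'}\Sigma_{II'}^2$. This norm is monotone on positive semi-definite matrices, and $a^2\Sigma\leq a^2\Sigma^1+a\Sigma^2$. Taking $\eta=\delta^{1/3}$ gives $\E\|\Sigma\|^2=o(1)$.

Now let $c_I=\Cov(g_I,Z|\F'_{l-1})$ and $|c|^2=N^{-D}\sum_Ic_I^2$. Then
$$|c|^2=\Cov\Big(N^{-D}\sum_Ic_Ig_I,Z\Big|\F'_{l-1}\Big)\leq|c|\,\|\Sigma\|^{1/2},$$
which proves the first claim.

For $w\in\V_0$, formula \eqref{second derivative} reads $x_0\partial^2_{\lambda_w}F=\E g_0^{(2)}(w,I,I')-(\E g_0(w,I))^2$. By Lemma \ref{additivity} and admissibility, the variance in the second claim is at most $C\delta$. The Lipschitz bound extends this to all $w$.
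\end{proof}

\subsection{Replacing a Spin by an Independent Copy}
\begin{proof}[Proof of Theorem \ref{factor}]
Let $\tau_l(j)$ be the states of $\sigma_j$ for the filtration $(\F'_l)$. Let $\rho$ be the law of $\tau_0(j)$ with $j$ uniform. We show that one argument of $u$, say the $r$-th, can be filled with an independent spin of cascade $\rho$ at a small cost. The result is again a test of amplitude $B$, so $D$ such steps prove the theorem.

Let $(\upsilon_l)$ be the chain of $u$, and let $j=I_r$. Write $\upsilon\otimes\tau$ for the state of the test obtained from $\upsilon$ by inserting an independent spin with state $\tau$ as the $r$-th argument. Then $g_l(\upsilon\otimes\tau,I)$ is Lipschitz in $\tau$ and does not depend on $j$. Define
$$Y_l=x_l^{-1}\log g_l(\upsilon_l\otimes\tau_l(j),I),\qquad\G_l=\F'_l\vee\sigma(\upsilon_0,\dots,\upsilon_l).$$
Thus $|Y_l|\leq B$ and $Y_{k+1}=u(\sigma_I)$. The recursion goes from $\G_l$ to $\G_{l-1}$ in two steps,
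$$\Phi_lY=L_{x_{l-1}}\big[L_{x_l}[Y|\F_{l-1}\vee\G_{l-1}]\big|\G_{l-1}\big],$$
and $\Phi_1\cdots\Phi_{k+1}Y_{k+1}=x_0^{-1}\log g_0(\upsilon_0,I)$. Telescoping with \eqref{lip} gives
\begin{equation}
\E\big|x_0^{-1}\log g_0(\upsilon_0,I)-Y_0\big|\leq e^{2B}\sum_{l=1}^{k+1}\E|\Phi_lY_l-Y_{l-1}|.
\label{telescope}
\end{equation}
We compare $\Phi_lY_l$ with $Y_{l-1}$ through the two variables
$$S_l=L_{x_l}[Y_l|\G_{l-1}],\qquad S'_l=L_{x_l}[h_{l-1}(w,I)|\F'_{l-1}]\Big|_{w=\upsilon_{l-1}\otimes\tau_{l-1}(j)}.$$

First we compare $S_l$ with $S'_l$. By \eqref{hrec},
\begin{align*}
e^{x_lS_l}&=\int\upsilon_{l-1}(d\upsilon)\,\E\big[g_l(\upsilon\otimes\tau_l(j),I)\big|\F'_{l-1}\big],\\
e^{x_lS'_l}&=\int\upsilon_{l-1}(d\upsilon)\int\tau_{l-1}(j)(d\tau)\,\E\big[g_l(\upsilon\otimes\tau,I)\big|\F'_{l-1}\big].
\end{align*}
Partition $\mc_l(\{\pm1\})$ into finitely many cells $O$ of diameter at most $\eta$, and pick $\tau_O\in O$. Up to $C\eta$, the difference of these two expressions is
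$$\int\upsilon_{l-1}(d\upsilon)\sum_O\Cov\big(g_l(\upsilon\otimes\tau_O,I),\mathbf 1_{\{\tau_l(j)\in O\}}\big|\F'_{l-1}\big).$$
The chain $\upsilon$ is independent of the system. Lemma \ref{decorrelation} applies for each fixed $j$, and $\eta$ is arbitrary. Hence
\begin{equation}
\E|S_l-S'_l|=o(1).
\label{one}
\end{equation}

Second, $Y_{l-1}$ is given by the formula for $S'_l$ with the exponent $x_{l-1}$ in place of $x_l$. By Lemma \ref{exponent}(i) and Proposition \ref{jumps}, we have $S'_l\geq Y_{l-1}$ and
\begin{equation}
\sum_l\E(S'_l-Y_{l-1})\leq C\omega_1(|\x|).
\label{two}
\end{equation}
This sum is also at most $C$, since each variance is at most $B^2$.

Third, $L_{x_{l-1}}[Y_l|\G_{l-1}]\leq\Phi_lY_l\leq S_l$. Since $S_l\geq\E[Y_l|\G_{l-1}]$, Lemma \ref{exponent}(ii) applies to $(Y_l)$ with $r_l=|S_l-Y_{l-1}|$, and $\sum\E r_l\leq C+o(1)$. Therefore
\begin{equation}
\sum_l\E|S_l-\Phi_lY_l|\leq C|\x|\sum_l\E\Var(Y_l|\G_{l-1})\leq C|\x|+o(1).
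\label{three}
\end{equation}
By \eqref{one}, \eqref{two} and \eqref{three}, the right side of \eqref{telescope} is at most $C(|\x|+\omega_1(|\x|))+o(1)$. The same bound, with another $C$, holds for the difference between
$$\Rs(u)=\frac{\E g_0(\upsilon_0,I)-1}{x_0}\qquad\text{and}\qquad\frac{\E g_0(\upsilon_0\otimes\tau_0(j),I)-1}{x_0}.$$

It remains to replace $\tau_0(j)$ by an independent sample from $\rho$. Average over the coordinates of $I$ other than $j$, and partition $\mc_0(\{\pm1\})$ as above. Up to $C\eta$, the error in $\E g_0$ is a finite sum of covariances between a bounded variable and $N^{-D}\sum_Ig_0(\upsilon_0\otimes\tau_O,I)$. It is $o(1)$ by the second claim of Lemma \ref{decorrelation}. Finally, choose $\delta_0$ so that the total of the $o(1)$ terms is at most $|\x|$.
\end{proof}

\section{The Variational Principle and the M\'ezard-Parisi Formula}
\label{principle}

\begin{thm}[The Pressure of Diluted Spin Glasses]
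\label{main}
Let $\theta$ be bounded and gauge invariant, let $\alpha>0$ and let $0\leq m<1$. Then $p_N(m)$ converges, and
$$\lim_{N\to\infty}p_N(m)=\inf_{\x,\,q}\Pp(q)=\lim_{\varepsilon\downarrow0}\ \inf_{\x,\,\rho}\big\{\Pmp(\rho):\Delta(\rho,\Gamma\rho)\leq\varepsilon\big\}.$$
The infima are over all $k$, all exponents with $x_0=m$, and all trial fields $q$ or spin cascades $\rho$.
\end{thm}

We prove the two bounds for $m>0$ and then let $m\to0$. With $H_N$ at level $0$ and $x_0=m$, the value of the system $H_N$ is $Np_N(m)$ for every $\x$.

\subsection{The Upper Bound}
\begin{prop}
\label{upper}
If $x_0=m>0$, then $\limsup_Np_N(m)\leq\Pp(q_0)$ for every trial field $q_0$.
\end{prop}
\begin{proof}
Fix $\varepsilon>0$. By inserting levels without randomness, which does not change $\Pp(q_0)$, we may assume $\omega_{K,b}(|\x|)\leq\varepsilon$. Put $\rho_0=\rho_{q_0}$ and $S=V(q_0)-\langle q_0,\rho_0\rangle$. By compactness, there is a finite set $\W$ of symmetric fields of amplitude $b$ with the following property. For any symmetric field $u$ of amplitude $b$, some $w\in\W$ satisfies $|\langle u,\rho\rangle-\langle w,\rho\rangle|\leq\varepsilon$ for all $\rho$.

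For $t\in[0,1]$ and $y\in[0,\infty)^\W$, consider the system with a Poisson number of clauses of mean $t\alpha N$. For each $w\in\W$, add a Poisson number of mean $Ny_w$ of copies of $w$, at uniform sites. All these numbers and sites are at level $0$. Add the perturbation with $D=K$, $B=b$ and $\delta_0$-nets $\V_l$. Take $A=2be^b$ and $\Lambda\geq\max(\delta_0^{-2}\sum|\V_l|,2A/\delta_0)$. Let $F_N(t,y,\lambda)$ be the value, and set
\begin{align*}
\Psi(t,y,\lambda)=F_N(t,y,\lambda)&-Nt\alpha\big(\En(\rho_0)+(4K+2)\varepsilon\big)\\
&-N\sum_{w\in\W}y_w\big(\langle w,\rho_0\rangle+\varepsilon\big)-\frac A\Lambda\sum_{w\in\V_0}\Big(\lambda_w-\frac{3\Lambda}2\Big)^2.
\end{align*}
Without clauses and perturbation the sites are independent. Hence $F_N(0,y,\lambda)=NV(\sum y_ww)+O(1)$, uniformly in $y$ and $\lambda$. By \eqref{tangent},
\begin{equation}
\Psi(0,y,\lambda)\leq NS-N\varepsilon\sum_wy_w+O(1).
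\label{initial}
\end{equation}
The derivative $\partial_t\Psi$ is bounded uniformly in $y$, so $\Psi$ attains its maximum at some $(t,y,\lambda)$.

Since $|\partial_{\lambda_w}F_N|\leq be^b<A$, the point $\lambda$ is interior to $[\Lambda,2\Lambda]^{\V_0}$. Thus $\partial^2_{\lambda_w}F_N\leq2A/\Lambda\leq\delta_0$. The perturbation is admissible at the maximum, and Theorem \ref{factor} provides a spin cascade $\rho$. By \eqref{first derivative}, the condition $\partial_{y_w}\Psi\leq0$ reads $\Rs(w)\leq\langle w,\rho_0\rangle+\varepsilon$. Therefore $\langle u,\rho\rangle\leq\langle u,\rho_0\rangle+4\varepsilon$ for all symmetric fields of amplitude $b$. By Theorem \ref{factor} and \eqref{monotone},
$$\Rs(\theta)\leq\En(\rho)+\varepsilon\leq\En(\rho_0)+(4K+1)\varepsilon.$$
As $\partial_tF_N=\alpha N\Rs(\theta)$, we get $\partial_t\Psi<0$ at the maximum. This forces $t=0$. By \eqref{initial}, $\Psi(1,0,\lambda)\leq NS+O(1)$, that is,
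$$p_N(m)\leq S+\alpha\En(\rho_0)+(4K+2)\alpha\varepsilon+O(1/N).\qedhere$$
\end{proof}

\subsection{The $AS^2$ Scheme}
\begin{prop}
\label{lower}
Let $m>0$ and $\varepsilon>0$. There are exponents with $x_0=m$ and a spin cascade $\rho$ such that
$$\Delta(\rho,\Gamma\rho)\leq\varepsilon,\qquad\Pmp(\rho)\leq\liminf_Np_N(m)+\varepsilon.$$
\end{prop}
\begin{proof}
Here $C$ depends only on $\alpha,K,b,m$. Fix $\eta>0$. Choose $d_0$ such that $\E[e^{(d+1)b}\mathbf 1_{\{d>d_0\}}]\leq\eta$ for a Poisson variable $d$ of mean $K\alpha$. Set $D=d_0K+1$ and $B=(d_0+1)b$. Choose $\x$ with $x_0=m$ and $\omega_{D,B}(|\x|)\leq\eta$, and fix $\delta_0$-nets $\V_l$. Let $F_N(\lambda)$ be the value of the perturbed system $H_N$. Let $G_N(\lambda)$ be the value of the {\it cavity system}, which is the same except that its mean number of clauses is $\alpha N-(K-1)\alpha$.

We first select $N$ and $\lambda$. Write $\mathrm{Av}$ for the average over $\lambda\in[\Lambda,2\Lambda]^{\V_0}$, and $\underline p=\liminf p_N(m)$. Since $F_N=Np_N(m)+O(1)$,
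$$\liminf_N\mathrm{Av}(F_{N+1}-F_N)\leq\underline p.$$
The first derivatives of $G_N$ in $\lambda$ are bounded by $Be^B$, and $\partial^2_{\lambda_w}G_N\geq-e^B/(m\Lambda)$ by \eqref{semiconvex}. So the average of $X=\sum_w(\partial^2_{\lambda_w}G_N)_+$ is $O(1/\Lambda)$, uniformly in $N$. If $\Lambda$ is large, there are therefore arbitrarily large $N$, and points $\lambda$, with
$$F_{N+1}-F_N+\sqrt\Lambda\,X\leq\underline p+\eta.$$
For large $N$ we have $F_{N+1}-F_N\geq-C$, by the decomposition below and \eqref{size}. Hence $X\leq C/\sqrt\Lambda$. For $\Lambda$ large, the perturbation of the cavity system is thus $\delta_0$-admissible. Let $\rho$ be the spin cascade given by Theorem \ref{factor} for the cavity system.

The system of size $N$ is the cavity system plus a Poisson number, of mean $(K-1)\alpha$, of clauses. The system of size $N+1$ is the cavity system plus a new uniform spin $s$ and the terms
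$$\sum_{a=1}^d\theta_a(s,\sigma_{i(a,2)},\dots,\sigma_{i(a,K)}),$$
where $d$ is Poisson of mean $K\alpha$ and the indices are uniform on $[N]$. This second description is exact up to Poisson processes of total intensity $O(1/N)$. These account for rounding the means, for clauses containing the new site twice, and for the perturbation. By \eqref{size}, they change every value below by $O(1/N)$.

Given the number $d$ of added clauses, each addition is a test with at most $dK$ arguments and amplitude $db$. The spin $s$ is part of its randomness at level $k+1$. We may also add one field $w$ of amplitude $b$, acting on $s$ or on a uniform site of $[N]$. Apply Theorem \ref{factor} when $d\leq d_0$, and the choice of $d_0$ otherwise. In all these cases, replacing the old spins by independent spins with cascade $\rho$ changes the value by at most $C\eta$. Thus, for $N$ large and up to errors $C\eta$,
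$$F_N-G_N\approx(K-1)\alpha\En(\rho),\qquad F_{N+1}-G_N\approx V(q_\rho).$$
This gives $\Pmp(\rho)\leq\underline p+C\eta$.

Now add the field $w$ to the system of size $N+1$. If $w$ acts on the new spin, then by \eqref{chain} the value is within $C\eta$ of
$$G_N+V(q_\rho)+m^{-1}\log\big(1+m\langle w,\Gamma\rho\rangle\big).$$
If $w$ acts on a uniform site of $[N]$, the value is within $C\eta$ of the same expression with $\rho$ in place of $\Gamma\rho$. The two values are equal, because the $N+1$ sites are exchangeable. Hence $\Delta(\rho,\Gamma\rho)\leq C\eta$. Take $\eta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Call $P_1$ and $P_2$ the two variational expressions. By \eqref{difference}, $P_1\leq P_2$. For $m>0$, Propositions \ref{upper} and \ref{lower} give
\begin{equation}
\limsup_Np_N(m)\leq P_1\leq P_2\leq\liminf_Np_N(m).
\label{sandwich}
\end{equation}

To treat $m=0$, we vary $x_0$ between $0$ and a small $m<x_1$, keeping the other exponents fixed. The operator $T_0$ does not change. For $|U|\leq B$, the quantity $RU$ changes by $O(m)$. For $q=cu$ of amplitude $B$ we have $|T_0U_q|\leq Bd$, so $V(q)$ changes by $O(m)$. The cascade $\rho_q$ changes only through the density $e^{x_0(T_0U_q-TU_q)}$ at level $0$, hence by $O(m)$ in total variation. The constants depend on $c$ and $B$, but not on $k$ or the other exponents. Consequently $\Pp(q)$ changes by $O(m)$ for each fixed $q$. Likewise $\Pmp(\rho)$ and $\Delta(\rho,\Gamma\rho)$ change by $O(m)$, uniformly in $\x$ and $\rho$. Finally, $0\leq p_N(m)-p_N(0)\leq Cm$ by \eqref{concentration}. Letting $m\to0$ in Propositions \ref{upper} and \ref{lower} gives \eqref{sandwich} for $m=0$.
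\end{proof}

At $m=0$, both $p_N(0)$ and $\Pp(q)$ change by at most $\alpha\,\E\|\theta-\theta'\|_\infty$ when $\theta$ is replaced by $\theta'$. By truncation, formula \eqref{intro formula} therefore holds whenever $\E\|\theta\|_\infty<\infty$, for instance for Gaussian couplings.

\subsection{An example of calculation: Constraint Satisfaction}
Let $f:\{\pm1\}^K\to\{0,1\}$ be any predicate. Let $\mathrm{OPT}_N$ be the largest number of constraints that can be satisfied simultaneously in the random instance with density $\alpha$ and uniform negations. Write $\Pp_\beta$ for the functional with $x_0=0$ and $\theta=\beta f(\epsilon_1\sigma_1,\dots,\epsilon_K\sigma_K)$.

\begin{cor}[The Optimum of a Random CSP]
For every predicate $f$ and every $\alpha>0$,
$$\frac{\mathrm{OPT}_N}N\longrightarrow\lim_{\beta\to\infty}\frac1\beta\inf_{\x,\,q}\Pp_\beta(q)\qquad\text{in probability.}$$
\end{cor}
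\begin{proof}
We have $0\leq\beta^{-1}\log Z_N-\mathrm{OPT}_N\leq N\beta^{-1}\log2$. By Theorem \ref{main} and \eqref{concentration}, $N^{-1}\log Z_N$ converges in probability for each $\beta$. Let $\beta\to\infty$.
\end{proof}

When the clause has the convexity required by interpolation, the constraint $\rho\approx\Gamma\rho$ can be dropped. We carry this out for $K$-SAT, where $\theta=-\beta\prod_j\mathbf 1_{\{\sigma_j=\epsilon_j\}}$.

\begin{cor}[The M\'ezard-Parisi Formula for $K$-SAT]
For every $K\geq2$, $\alpha>0$, $\beta>0$ and $0\leq m<1$, the $K$-SAT model satisfies
$$\lim_{N\to\infty}p_N(m)=\inf_{\x,\,\rho}\Pmp(\rho).$$
\end{cor}
\begin{proof}
Apply Lemma \ref{tree} with $\kappa=1-e^{-\beta}$ and $z_j=\mathbf 1_{\{\sigma^j=\epsilon_j\}}$, and average over level $0$. For $m>0$ this gives
$$\En(\rho_1,\dots,\rho_K)=-\frac1m\sum_\gamma b_\gamma\kappa^{|\gamma|}\prod_{j=1}^K\bar\phi_\gamma(\rho_j),\qquad\bar\phi_\gamma\geq0.$$
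For $y,z\geq0$ we have $z^K-Kzy^{K-1}+(K-1)y^K\geq0$. So the bracket in \eqref{difference} is nonpositive for all $\rho$ and $\rho'$. This persists at $m=0$ by continuity. Hence $\Pmp(\rho)\geq\Pp(q_\rho)\geq\lim p_N(m)$ for every $\rho$. The reverse inequality is contained in Theorem \ref{main}.
\end{proof}

\appendix

\section{Topology on the Cascades}
\label{app:topo}
We give $\{\pm1\}$ the discrete distance and $[-B,B]^{\{\pm1\}^D}$ the uniform distance. Given the distance on $\mc_l(S)$, the space $\mc_{l-1}(S)$ carries the associated Kantorovich distance. By induction, all these spaces are compact.

Let $w,w'\in\mc_l$. Run the two chains together, using at each step an optimal coupling chosen measurably. Each chain keeps its transition law in the joint filtration, and the endpoints satisfy $\E\|u-u'\|_\infty=\mathrm{dist}(w,w')$. By \eqref{lip},
$$|h_l(w,I)-h_l(w',I)|\leq e^{2B}\,\mathrm{dist}(w,w').$$
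With regular conditional distributions, this holds for all $w,w'$ simultaneously. The same coupling shows that the response to two independent copies of $w$ is Lipschitz in $w$. It also shows that the response to $\upsilon\otimes\tau$ is Lipschitz in $\tau$, and that $\langle u,\rho\rangle$ is Lipschitz in $u$ uniformly in $\rho$. The constants depend only on the amplitude.

\section{Poisson Differentiation Formulas}
\label{app:poisson}
Add to a system an independent Poisson number $d$, of mean $c$ and at level $l$, of terms bounded by $B$. By monotonicity, the change of the value lies between $T(-Bd)$ and $T(Bd)=c(e^{x_lB}-1)/x_l$. Therefore
\begin{equation}
|F(c)-F(0)|\leq cBe^B.
\label{size}
\end{equation}

Suppose that $x_0>0$, that $d$ is at level $0$, and that the terms are independent copies of $u(\sigma_I)$. If $F_d$ is the value with exactly $d$ terms, then
$$e^{x_0F(c)+c}=\sum_{d\geq0}\frac{c^d}{d!}e^{x_0F_d}.$$
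Let $a_n$ be the factor by which $e^{x_0F(c)}$ is multiplied when $n$ further copies are added. Differentiating the series gives
\begin{equation}
F'(c)=\frac{a_1-1}{x_0}=\Rs(u),
\label{first derivative}
\end{equation}
\begin{equation}
x_0F''(c)=a_2-a_1^2.
\label{second derivative}
\end{equation}
The logarithm of the series is convex in $\log c$, so that
\begin{equation}
x_0F''(c)\geq-a_1/c\geq-e^B/c.
\label{semiconvex}
\end{equation}

Finally, adding or removing one clause changes $\log Z_N$ by at most $b$. The usual martingale argument for Poisson functionals then gives
\begin{equation}
\log\E\,e^{s(\log Z_N-\E\log Z_N)}\leq C s^2N\qquad(|s|\leq1),
\label{concentration}
\end{equation}
where $C$ depends only on $\alpha$ and $b$.

\end{document}
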